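\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\begin{document}

\title{A presentation of the $K$-theoretic Hall algebra of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

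\begin{abstract}
We describe by generators and relations the $K$-theoretic Hall algebra of $0$-dimensional sheaves on any smooth quasi-projective complex surface. We use algebraic $K$-theory with rational coefficients, higher $K$-groups included. The generators have length one, and there are three explicit families of relations, in lengths two and three. We also obtain the algebra from a lattice in the elliptic Hall algebra by a universal local-to-global construction, and deduce an $SL_2(\Z)$ symmetry which mixes length and weight.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $S$ be a smooth quasi-projective surface over $\C$, and let $Coh_n$ be the stack of sheaves of length $n$ on $S$. For a scheme or a quotient stack $X$ we put $K(X)=\bigoplus_i G_i(X)\otimes\Q$, and we write $K_0(X)$ for the summand $i=0$. Convolution along short exact sequences turns
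$$\cH(S)=\bigoplus_{n\ge0}K(Coh_n)$$
into an associative algebra. This was proved by Zhao \cite{Z} for Grothendieck groups of projective surfaces, and in greater generality in \cite{KV,PS}.

The problem is to say which algebra this is. For $\mathbb A^2$, after working equivariantly and inverting the equivariant parameters, one finds one half of the elliptic Hall algebra \cite{SV,N1,VV}. For a projective surface, Zhao constructs a homomorphism $\tau$ to a shuffle algebra, but $\tau$ always has a kernel (Corollary \ref{cor:tau}). A general surface has no torus action. Moreover, when $p_g>0$ the group $K_0(S)$ is infinite-dimensional and the K\"unneth formula fails, so the algebra cannot be identified by counting dimensions.

\subsection{Description of the Results}

Since $Coh_1=S\times B\Gm$, the natural substitute for the free algebra on sheaves of length one is
$$\cF=\bigoplus_{n\ge 0}\cF_n,\qquad \cF_n=K(Coh_1^n)=K(S^n)[z_1^{\pm1},\dots,z_n^{\pm1}],$$
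with the external product. Complete flags of sheaves define a homomorphism $\mu:\cF\to\cH(S)$. The symmetric group acts on $\cF_n$ by permuting the factors of $S^n$ and the variables simultaneously. Let $s_i$ be the transposition $(i,i+1)$, and let $\Delta_i:S^{n-1}\to S^n$ be the corresponding diagonal. With $\Omega=\Omega^1_S$ and $\omega=\det\Omega$, put
\begin{align*}
\kappa&=\tfrac12\big([\Omega]+[\Omega^\vee]+[\omega]+[\omega^{-1}]\big)-3,\\
Q&=(z_1-z_2)^3-\frac{\kappa\boxtimes1+1\boxtimes\kappa}{2}\,z_1z_2(z_1-z_2)
+\frac{\Delta_*(1-[\omega^{-1}])}{2}\,z_1z_2(z_1+z_2),\\
W&=(z_1+z_3)(z_1z_3-z_2^2).
\end{align*}
We write $Q_i$ and $W_i$ for these elements placed in consecutive positions starting at $i$.

\begin{theorem}\label{thm:main}
The map $\mu:\cF\to\cH(S)$ is surjective. Its kernel is spanned by the following elements, where $F\in\cF_n$:
\begin{enumerate}[label=\textup{(R\arabic*)}]
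\item $F-s_iF$, where $\Delta_i^*F=0$;
\item $Q_iF$, where $s_iF=F$;
\item $W_iF$, where $s_iF=s_{i+1}F=F$.
\end{enumerate}
\end{theorem}

The proof goes through one algebra which does not depend on $S$. Let $C_n$ be the stack of $\C[[x,y]]$-modules of length $n$, and let $A=\bigoplus_nK_0^{GL_2}(C_n)$ with its Hall product. It is an algebra over $R=\Q[q_1^{\pm1},q_2^{\pm1}]^{\Sym}$, where $q_1,q_2$ are the weights of $x,y$. We will see that $A$ is torsion-free and that
$$\{a,b\}=\frac{ab-ba}{\hbar},\qquad \hbar=(1-q_1)(1-q_2),$$
lies in $A$ for all $a,b\in A$. The ring $R$ acts on $K(S)$ by $q_1+q_2\mapsto[\Omega]$ and $q_1q_2\mapsto[\omega]$.

\begin{definition}\label{def:int}
Let $\int_SA$ be the quotient of $\bigoplus_{k\ge0}A_{>0}^{\otimes k}\otimes_{R^{\otimes k}}K(S^k)$ by the relations
\begin{align}
\langle\dots,a,b,\dots\rangle(\Delta_{i*}\gamma)&=\langle\dots,ab,\dots\rangle(\gamma),\label{eq:P}\\
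\langle\dots,a,b,\dots\rangle(\gamma)-\langle\dots,b,a,\dots\rangle(s_i\gamma)&=\langle\dots,\{a,b\},\dots\rangle(\Delta_i^*\gamma).\label{eq:C}
\end{align}
Here $\langle a_1,\dots,a_k\rangle(\gamma)$ stands for $a_1\otimes\dots\otimes a_k\otimes\gamma$, and $a,b$ occupy the positions $i,i+1$. The product is concatenation.
\end{definition}

\begin{theorem}\label{thm:local}
There is an isomorphism of algebras $\int_SA\cong\cH(S)$.
\end{theorem}

The algebra $\cH(S)$ is graded by $\Z^2$: by the length, and by the weight of the scalar automorphisms. The generators of the elliptic Hall algebra give elements $p_v$, for $v\in\Z_{>0}\times\Z$, in a localization of $A$ which still acts on $K(S)$. For a convex cone $D$ in the open right half-plane, let $\cH_D\subset\cH(S)$ be the subalgebra spanned by the classes $\langle p_{v_1},\dots,p_{v_k}\rangle(\gamma)$ with all $v_i\in D$.

\begin{theorem}\label{thm:sl2}
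Let $g\in SL_2(\Z)$, and suppose that $D$ and $gD$ lie in the open right half-plane. Then $p_v\mapsto p_{gv}$ induces an isomorphism of algebras $\cH_D\cong\cH_{gD}$.
\end{theorem}

The key geometric statement is that \eqref{eq:C} holds in $\cH(S)$. A commutator of punctual classes is supported on the diagonal, but restriction to the diagonal only determines its product with $\hbar$, which is nilpotent on $S$. We therefore deform $S\times S$ to the normal cone of the diagonal and keep the action of $\Gm$. There $\hbar$ is not a zero divisor.

The results are rational, and we give no integral presentation. We also say nothing about sheaves whose support has positive dimension.

\subsection{Structure of the Paper}

Section \ref{sec:K} collects the facts we use about equivariant $K$-theory and Hall products. In Section \ref{sec:punct} we study punctual sheaves and prove the commutator formula. Section \ref{sec:lie} presents the Lie algebra which appears in the classical limit, and Section \ref{sec:pbw} identifies the classical limit of $A$. Theorems \ref{thm:main} and \ref{thm:local} are proved in Section \ref{sec:surface}. Section \ref{sec:eha} treats Theorem \ref{thm:sl2} and the map $\tau$.

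\subsection{Relations to Other Work}

In Borel--Moore homology, Kapranov and Vasserot \cite{KV} proved a PBW theorem, and Davison \cite{Dav} determined the algebra of the plane. Mellit, Minets, Schiffmann and Vasserot \cite{MMSV} gave a presentation for surfaces with pure cohomology. This is the closest earlier result, and it is an input to the work \cite{DHKSV} on $\chi$-independence. Our relations are multiplicative counterparts of theirs. Their theorem does not see homologically trivial cycles or higher $K$-groups, and our proof does not use it.

For the plane, the quadratic and cubic relations are those of Schiffmann \cite{Sch}. An integral form coming from semi-nilpotent commuting matrices is studied by Negu\c{t} in \cite{N5}. For surfaces, Negu\c{t} found quadratic relations between Hecke operators \cite{N2}. He then proved commutation relations of the form \eqref{eq:C} for operators on certain smooth moduli spaces of stable sheaves \cite{N3}. The shape of \eqref{eq:C} is thus due to him. What we add is that such relations hold in the Hall algebra itself, for every surface, and that there are no others. A different approach to generators, by semiorthogonal decompositions, is due to P\u{a}durariu \cite{Pa} and P\u{a}durariu--Toda \cite{PT}.

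The argument over the strata of $\Sym^nS$ in Theorem \ref{thm:pbw} follows the pattern of \cite{dCM,KV}. Lemma \ref{lem:rank} is a $K$-theoretic relative of Lehn's formula \cite{Le}.

\section{Equivariant $K$-theory and Hall Products}\label{sec:K}

Our stacks are quotients of quasi-projective schemes, over a field containing $\C$, by linear algebraic groups. Representation rings have rational coefficients.

\subsection{Standard Facts}

We use d\'evissage, localization sequences, homotopy invariance and continuity \cite{Th}. By d\'evissage, nilpotents in structure sheaves can be ignored. We also use the following consequences.
\begin{enumerate}[label=(K\arabic*)]
\item Replacing a group by a Levi factor does not change equivariant $K$-theory.
\item If $L\subset GL_n$ is a Levi subgroup, then $K^L(X)=K^{GL_n}(X)\otimes_{Rep(GL_n)}Rep(L)$.
\item Suppose that $X$ is covered by finitely many invariant open sets, each with an invertible function of weight $\chi_j$. Then its equivariant $K$-theory vanishes after inverting all $1-\chi_j$.
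\end{enumerate}
These statements have the evident analogues for equivariant Chow groups, which we index by the dimension of the stack.

\begin{theorem}[Edidin--Graham \cite{EG}]\label{thm:rr}
The Riemann--Roch map identifies the completion of $K_0^G(X)$ at the augmentation ideal with $\prod_dCH_d([X/G])_\Q$. It is compatible with Chern characters and proper pushforward, and with Gysin maps up to Todd classes.
\end{theorem}

\subsection{Hall Products in Families}

A \emph{family of surfaces} is a smooth quasi-projective morphism $\cS\to B$ of relative dimension two. Let $Z=\sum n_i\sigma_i$ be a sum of sections, and let $Coh_Z$ be the stack of sheaves in the fibres with support cycle $Z$. Exact sequences $0\to M'\to M\to M''\to0$ give a diagram
$$Coh_{Z'}\times_BCoh_{Z''}\xleftarrow{\ gr\ }Corr\xrightarrow{\ ev\ }Coh_{Z'+Z''}$$
in which $ev$ is proper. The map $gr$ is the truncation of the derived linear stack attached to $R\mathrm{Hom}(M'',M')[1]$, a perfect complex of amplitude $[-1,1]$. Pullback to this derived stack preserves bounded coherent complexes, and so defines $gr^!$ on all $K$-groups \cite{PS,Kh}. On $K_0$ it is the refined Gysin map of \cite{Z}. The Hall product is $ev_*gr^!$. It has the following properties.
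\begin{enumerate}[label=(H\arabic*)]
\item It is associative \cite{Z,KV,PS}.
\item It is linear over the $K$-theory of vector bundles on $B$. By derived base change, it commutes with proper pushforward, flat pullback and Gysin pullback along $B'\to B$, and with the boundary maps of localization sequences in $B$.
\item Where $Z'$ and $Z''$ are disjoint, the complex is acyclic and the product is induced by the direct sum.
\item For $\mathbb A^2$, let $\mathfrak n$ be the space of upper off-diagonal blocks. Then $gr^!$ is the pullback to the space $\mathfrak n^2$ of off-diagonal blocks of $x$ and $y$, followed by the Gysin map for the equation $[x,y]=0$ in $\mathfrak n$.
\end{enumerate}

\section{Punctual Sheaves}\label{sec:punct}

\subsection{A Stratification}\label{sec:strata}

We take $C_n=[N_n/GL_n]$, where $N_n$ is the reduced variety of commuting nilpotent pairs $(x,y)$. Let $T\subset GL_2$ be the diagonal torus.

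Suppose that $x$ has $m_i$ Jordan blocks of size $i$. Its centralizer is an algebra with radical $\mathfrak r$ and semisimple quotient $\prod_i\mathfrak{gl}_{m_i}$. An element $y$ of it is nilpotent exactly when its image $\bar y=(\bar y_i)$ is nilpotent. We stratify $C_n$ by the numbers $m_{ij}$ of blocks of size $j$ in $\bar y_i$.

A stratum is the quotient of the affine space $y+\mathfrak r$ by an extension of the centralizer $Z(\bar y)$ by $1+\mathfrak r$. It has dimension $-\dim Z(\bar y)$. The acting group has Levi factor $L=\prod GL_{m_{ij}}$, and $T\times L$ fixes the point
$$\bigoplus_{i,j}\C[x,y]/(x^i,y^j)\otimes\C^{m_{ij}}.$$
The open stratum $C_n^\circ$, where $x$ has one block, has dimension $-1$. All other strata have smaller dimension.

\subsection{A K\"unneth Formula}

For $N\ge\max(n,2)$, the group $\mathrm{Aut}(\C[x,y]/(x,y)^N)$ acts on $N_n$. It has Levi factor $GL_2$, so by (K1) every class in $A_n$ is equivariant for it. A section $\sigma$ of a family $\cS\to B$ has a torsor of coordinates under this group. Up to nilpotents, $Coh_{n\sigma}$ is the associated bundle with fibre $C_n$. External tensor product therefore gives a map
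\begin{equation}\label{eq:kun}
A_n\otimes_RK(B)\to K(Coh_{n\sigma}),
\end{equation}
where $R$ acts through the conormal bundle of $\sigma$. We write $a_\sigma$ for the image of $a\otimes1$.

\begin{lemma}\label{lem:kun}
The $R$-module $A_n$ is projective. The map \eqref{eq:kun} is bijective if $B$ is a scheme $Y$, or $Y\times B\Gm$, or $Y\times[\mathbb A^1/\Gm]$.
\end{lemma}

\begin{proof}
Let $X$ be a stack with a $T$-action. By (K1) and homotopy invariance, the product of $X$ with a stratum has $T$-equivariant $K$-theory $Rep(L)\otimes K^T(X)$. Classes in $K_0$ of a stratum extend to its closure, so all boundary maps vanish. Hence $K_0^T(C_n)$ is free over $Rep(T)$, and
\begin{equation}\label{eq:kunT}
K^T(C_n\times X)=K_0^T(C_n)\otimes_{Rep(T)}K^T(X).
\end{equation}
By (K2) we have $K_0^T(C_n)=A_n\otimes_RRep(T)$, and $Rep(T)$ is free over $R$. So $A_n$ is projective, and \eqref{eq:kun} is bijective when the torsor reduces to $T$.

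In the cases listed, $B$ has a stratification on whose pieces such a reduction exists: choose local coordinates, homogeneous ones if $\Gm$ is present. As $A_n$ is flat, the five lemma finishes the proof.
\end{proof}

Let $\fm\subset R$ be the augmentation ideal and put $\bar A=A/\fm A$. The lemma gives $\bar A_n=K_0(C_n)$. The ideal $\fm$ acts nilpotently on $K(Y)$ for a scheme $Y$, so over schemes we may also use classes in the localization $A_\fm$.

\subsection{The Commutator Formula}

Consider the constant family with fibre $S$. Over $B=S$ it has the diagonal section $\delta$, and over $B=S^2$ it has the two tautological sections $\sigma_1,\sigma_2$. We write $*$ for the Hall product in a family.

\begin{proposition}\label{prop:comm}
Let $a\in A_m$ and $b\in A_n$. Then $ab-ba\in\hbar A$, and
$$a_\delta*b_\delta=(ab)_\delta,\qquad a_{\sigma_1}*b_{\sigma_2}-b_{\sigma_2}*a_{\sigma_1}=\Delta_*\{a,b\}_\delta .$$
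The second equality holds in $K_0(Coh_{m\sigma_1+n\sigma_2})$.
\end{proposition}

\begin{proof}
\step{1} Let $\cS\to B$ be any family with a section $\sigma$. Its base change to $\cS$ has two sections: $\sigma$ and the tautological section $\rho$. They meet along $\sigma:B\to\cS$. By (H3), the class $a_\sigma*b_\rho-b_\rho*a_\sigma$ vanishes away from this locus. So it equals $\sigma_*c$ for some $c\in K_0(Coh_{(m+n)\sigma})$. Apply $\sigma^!$. By (H2) and the self-intersection formula,
\begin{equation}\label{eq:hc}
\hbar\, c=a_\sigma*b_\sigma-b_\sigma*a_\sigma .
\end{equation}
For $[\mathbb A^2/GL_2]\to BGL_2$ with its zero section, this says that $ab-ba\in\hbar A$.

\step{2} Now take the deformation of $S\times S$ to the normal cone of the diagonal, and divide by $\Gm$. By the first projection, this is a family of surfaces over $B=S\times[\mathbb A^1/\Gm]$ with a section $\sigma$. Over the open substack $S$ it is $(S\times S,\delta)$. Over $B_0=S\times B\Gm$ it is a vector bundle with its zero section, hence a flat pullback of the family over $BGL_2$.

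By Lemma \ref{lem:kun} and homotopy invariance, restriction to $B_0$ is an isomorphism
\begin{equation}\label{eq:rees}
K_0(Coh_{(m+n)\sigma})\cong A_{m+n}\otimes_RK_0(S)[t^{\pm1}].
\end{equation}
The equality $a_\sigma*b_\sigma=(ab)_\sigma$ holds over $B_0$, so it holds over $B$.

\step{3} The conormal bundle of $\sigma$ has class $t[\Omega]$. So $\hbar$ acts on \eqref{eq:rees} by $1-t[\Omega]+t^2[\omega]$. This is not a zero divisor in $K_0(S)[t^{\pm1}]$, and $A_{m+n}$ is flat. Thus \eqref{eq:hc} forces $c=\{a,b\}_\sigma$. Restricting to $S\subset B$ gives both formulas.
\end{proof}

Let $a_i\in A_{n_i}$ and $\gamma\in K(S^k)$. Over $B=S^k$, form the product $(a_1)_{\sigma_1}*\dots*(a_k)_{\sigma_k}$ and multiply it by $\gamma$. Push the result forward along the finite map to $Coh_{n_1+\dots+n_k}$. We denote the class obtained by $\langle a_1,\dots,a_k\rangle(\gamma)\in\cH(S)$. If $e_k\in A_1=R[z^{\pm1}]$ denotes $z^k$, then
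$$\mu(\gamma\, z_1^{k_1}\cdots z_n^{k_n})=\langle e_{k_1},\dots,e_{k_n}\rangle(\gamma).$$

Let $\ell_m$ be the element of the group ring of the symmetric group which sends a word $X_1\cdots X_m$ to $[\dots[X_1,X_2],\dots,X_m]$. Let $\beta_m:R[z_1^{\pm1},\dots,z_m^{\pm1}]\to A_m$ be the $R$-linear map sending $z_1^{k_1}\cdots z_m^{k_m}$ to $\{\dots\{e_{k_1},e_{k_2}\},\dots,e_{k_m}\}$.

\begin{corollary}\label{cor:PC}
The relations \eqref{eq:P} and \eqref{eq:C} hold in $\cH(S)$, so there is a homomorphism $\int_SA\to\cH(S)$. For $\gamma\in K(S^m)$ and $f\in\Q[z_1^{\pm1},\dots,z_m^{\pm1}]$,
\begin{equation}\label{eq:lie}
\mu\big(\ell_m(\gamma f)\big)=\langle\beta_m(f)\rangle(\gamma|_{S}),
\end{equation}
where $S\subset S^m$ is the small diagonal. The same holds inside longer words.
\end{corollary}

\begin{proof}
Multiply the identities of Proposition \ref{prop:comm} by the remaining factors, using (H1) and (H2). Then multiply by $\gamma$ and apply the projection formula. This gives \eqref{eq:P} and \eqref{eq:C}. Formula \eqref{eq:lie} follows from \eqref{eq:C} by induction on $m$.
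\end{proof}

\subsection{Relations in Lengths Two and Three}

Let $\mu_A:R[z_1^{\pm1},\dots,z_n^{\pm1}]\to A_n$ send $z_1^{k_1}\cdots z_n^{k_n}$ to $e_{k_1}\cdots e_{k_n}$. Put $q=q_1q_2$ and
$$g(z_1,z_2)=(z_1-q_1z_2)(z_1-q_2z_2)(z_1-q^{-1}z_2).$$
Regard $\kappa$ as an element of $\fm$. The antisymmetric and symmetric parts of $g$ are
$$g_-=(z_1-z_2)^3-\kappa z_1z_2(z_1-z_2),\qquad g_+=\tfrac12\hbar(1-q^{-1})z_1z_2(z_1+z_2).$$

\begin{lemma}\label{lem:rel}
For symmetric Laurent polynomials $f$ in two and three variables respectively,
\begin{equation}\label{eq:rel}
\beta_2(g_-f)+(1-q^{-1})\,\mu_A\big(z_1z_2(z_1+z_2)f\big)=0,\qquad \beta_3(fz_1/z_2)=0.
\end{equation}
\end{lemma}

\begin{proof}
We have $W=z_1z_2z_3\,\ell_3(z_1/z_2)$, and $A$ is torsion-free. So it is enough to prove $\mu_A(gf)=0$ and $\mu_A(Wf)=0$ after tensoring with $\Q(q_1,q_2)$.

The functions $\operatorname{tr}(x^iy^j)$ with $i+j>0$ have nontrivial $T$-weights and cut out $N_n$ in the commuting variety. By (K3), $A_n\otimes\Q(q_1,q_2)$ is therefore the localized $K$-group of the whole commuting variety. This group injects, by pushforward, into that of $\mathfrak{gl}_n^2$; see \cite{VV} and \cite{N4}. By (H4), the pushforward of $\mu_A(f)$ is
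\begin{equation}\label{eq:shuffle}
\hbar^n\Sym\Big[f\prod_{i<j}\zeta(z_i/z_j)\Big],\qquad \zeta(u)=\frac{(1-q_1u)(1-q_2u)(1-q/u)}{1-u}.
\end{equation}
Up to an antisymmetric factor, $\zeta(z_1/z_2)$ equals $g(z_2,z_1)$. This gives $\mu_A(gf)=0$.

The vanishing of \eqref{eq:shuffle} for $Wf$ is the cubic relation of \cite{Sch}. It can also be checked directly. The polynomial $W$ is invariant under $z_1\leftrightarrow z_3$ and has zero symmetrization, so only the terms quadratic in $g_+/g_-$ survive. Their sum is a multiple of
$$\sum_{\mathrm{cyclic}}(z_2^2-z_1z_3)\Big(\frac{(z_1-z_3)^3}{z_1z_3}-\kappa(z_1-z_3)\Big).$$
The coefficient of $\kappa$ is zero. The rest vanishes because $\sum u_i^3=3u_1u_2u_3$ whenever $\sum u_i=0$.
\end{proof}

\section{A Current Lie Algebra}\label{sec:lie}

Let $\fw$ be the Lie algebra over $\Q$ with basis $P_v$, $v\in\Z_{>0}\times\Z$, and bracket
$$[P_u,P_v]=\det(u,v)P_{u+v}.$$
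We call the first coordinate of $v$ its length.

\begin{proposition}\label{prop:lie}
Let $E$ be a commutative unital $\Q$-algebra. The Lie algebra $\fw\otimes E$ has generators $e_a(\alpha)=P_{(1,a)}\otimes\alpha$, linear in $\alpha$, and the following defining relations:
\begin{gather}
[e_a(\alpha),e_b(\beta)]=[e_a(\alpha\beta),e_b(1)],\label{eq:L1}\\
\sum_{j=0}^3(-1)^j\tbinom3j[e_{a+3-j}(\alpha),e_{b+j}(\beta)]=0,\label{eq:L2}\\
\sum_{\{i,j,k\}=\{1,2,3\}}\big[[e_{a_i+1}(\alpha_i),e_{a_j-1}(\alpha_j)],e_{a_k}(\alpha_k)\big]=0.\label{eq:L3}
\end{gather}
The last sum is over all six orderings.
\end{proposition}

\begin{proof}
Let $\mathfrak l$ be the Lie algebra with this presentation. The relations hold in $\fw\otimes E$, so there is a surjection $\mathfrak l\to\fw\otimes E$. We prove by induction on $n\ge2$ that it is bijective in each degree $(n,l)$. For shorter lengths we identify the two algebras.

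Apply a rational shear to all degrees, so that $(n,l)$ becomes $(n,0)$. Determinants do not change, and the generators are now indexed by $a\in\Z-l/n$. The component in question is spanned by
$$f(a;\alpha,\beta)=[P_{(1,a)}\alpha,\,P_{(n-1,-a)}\beta].$$
It suffices to show that $f(a;\alpha,\beta)=a\,\lambda(\alpha\beta)$ for some linear map $\lambda$.

If $n=2$, then $f$ depends only on $a$ and $\alpha\beta$ by \eqref{eq:L1}. It is odd in $a$, and its third differences vanish by \eqref{eq:L2}. So it is linear in $a$. From now on $n\ge3$.

\step{1} Put $h(a;\alpha,\beta)=[P_{(2,a)}\alpha,P_{(n-2,-a)}\beta]$. The Jacobi identity gives
\begin{multline}\label{eq:jac}
(b-a)\,h(a+b;\alpha\beta,\gamma)\\
=(b+(n-1)a)f(b;\beta,\alpha\gamma)-(a+(n-1)b)f(a;\alpha,\beta\gamma).
\end{multline}
Taking $a=b\ne0$ and $\beta=1$ shows that $f(a;\alpha,\gamma)=f(a;1,\alpha\gamma)$. Taking $a=0$, $b\ne0$ and $\gamma=1$ then shows that $f(0;\alpha,\beta)$ depends only on $\alpha\beta$. By \eqref{eq:jac} the same is true of $h$. We fix this product and drop it from the notation.

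\step{2} If $n=3$, relation \eqref{eq:L3} reads $f(a)+f(b)+f(c)=0$ whenever $a+b+c=0$. Hence $f$ is linear.

\step{3} Let $n\ge4$ and $m=n-2$. By induction $[P_{(1,c)},P_{(2,2c)}]=0$. Bracketing with $P_{(n-3,-3c)}$ gives $h(2c)=2f(c)$ for $c\ne0$. So \eqref{eq:jac} yields
\begin{equation}\label{eq:rec}
4jf(c)=(nc-mj)f(c+j)-(nc+mj)f(c-j)\qquad(c\ne0).
\end{equation}
Linear functions $f$, with the corresponding $h$, solve these equations. Fix $c>2$ and subtract such a solution so that $f(c)=0$. Using \eqref{eq:rec} with $j=1$ at $c$ and at $c\pm1$, we find an element $\nu$ with
$$f(c\pm1)=(nc\pm m)\nu,\qquad f(c\pm2)=\pm\frac{4(nc\pm m)}{nc\pm2}\,\nu .$$
The case $j=2$ at $c$ becomes
$$\Big(\frac{(nc-2m)(nc+m)}{nc+2}+\frac{(nc+2m)(nc-m)}{nc-2}\Big)\nu=0 .$$
Both fractions are positive, so $\nu=0$. By \eqref{eq:rec}, $f$ vanishes at all arguments $\ge c$. By \eqref{eq:jac}, $h$ vanishes at all large arguments. Finally, \eqref{eq:jac} with $b\gg0$ gives $f(a)=0$ for every $a$.
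\end{proof}

\section{The Classical Limit of the Punctual Algebra}\label{sec:pbw}

By Proposition \ref{prop:comm}, the algebra $\bar A$ is commutative and $\{\,,\}$ is a Poisson bracket on it. Reduce \eqref{eq:rel} modulo $\fm$ and apply Proposition \ref{prop:lie} with $E=\Q$. We get a homomorphism of Poisson algebras
$$\phi:\Sym(\fw)\to\bar A,\qquad P_{(1,k)}\mapsto e_k .$$

\begin{theorem}\label{thm:punct}
The map $\phi$ is an isomorphism.
\end{theorem}

We first prove two lemmas.

\subsection{Generic Ranks}

\begin{lemma}\label{lem:rank}
For $v=(n,l)$, the class $\phi(P_v)$ has rank one on $C_n^\circ$.
\end{lemma}

\begin{proof}
We have $K_0^T(C_n^\circ)=Rep(T)[z^{\pm1}]$, where $z$ is the class of $M/xM$. Write $a^\circ$ for the restriction of $a\in A_n$. With $[n]=1+q_1+\dots+q_1^{n-1}$, the tangent class of $C_n^\circ$ is
$$T_n=q_2^{-1}([n]-1)-[n].$$

Consider extensions with $M'\in C_m$, $M''\in C_n$ and $M\in C^\circ_{m+n}$. Then $M'=x^nM$. This also holds in families: $M$ is locally $\mathcal O[x]/(x^{m+n})$, and $y$ is a polynomial in $x$ without constant term. So this open part of $Corr$ is the smooth stack $C_{m+n}^\circ$, and it maps to $C_m^\circ\times C_n^\circ$. On it,
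$$\chi(M'',M')=(1-q_1^{-1})(1-q_2^{-1})[n]^\vee q_1^n[m]=(1-q_2^{-1})\big([m+n]-[m]-[n]\big).$$
The excess bundle of $gr^!$ therefore has class
$$T_{m+n}-\big(T_m+T_n-\chi(M'',M')\big)=q_2^{-1}.$$
If $a$ and $b$ have degrees $(m,k)$ and $(n,l)$, it follows that $(ab)^\circ=(1-q_2)q_1^{nk}a^\circ b^\circ$. Hence
$$\{a,b\}^\circ=\frac{q_1^{nk}-q_1^{ml}}{1-q_1}\,a^\circ b^\circ .$$
At $q_1=1$ the coefficient is $ml-nk$, the structure constant of $\fw$. The lemma follows by induction on the length.
\end{proof}

\subsection{Factorization}

For the rest of this section we extend scalars to $\C$. Let $(\mathsf h,\mathbb G)$ be either $(K_0,\Gm)$ or $(CH,\mathbb G_a)$. The group $\mathsf h(C_n)$ is a module over $\Lambda_n=\mathcal O(\Sym^n\mathbb G)$. It is finitely generated, because this is true for each stratum.

\begin{lemma}\label{lem:fact}
Let $\xi\in\mathbb G^n$ have $r$ distinct coordinates, in blocks of sizes $n_1,\dots,n_r$. The Hall product induces an isomorphism from the completion of $\mathsf h(\prod C_{n_i})$ at $\xi\in\prod\Sym^{n_i}\mathbb G$ to the completion of $\mathsf h(C_n)$ at $\xi\in\Sym^n\mathbb G$.
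\end{lemma}

\begin{proof}
Let $L\subset P\subset GL_n$ be the corresponding Levi and parabolic subgroups, and let $\mathfrak n$ be the nilradical of $P$. By (K2) and (K3), pushforward along $\prod N_{n_i}\subset N_n$ is an isomorphism on $\mathsf h^L$ after localizing at $\xi$. The Euler class $e(\mathfrak n)$ is invertible at $\xi$.

We now use (H4). After localization, pullback to $\mathfrak n^2$ is pushforward along the zero section divided by $e(\mathfrak n)^2$. On classes pushed forward from the zero section, the Gysin map is multiplication by $e(\mathfrak n)$. So the resulting map $\mathsf h^L(\prod N_{n_i})\to\mathsf h^L(N_n)$ is a unit times pushforward.

It remains to push forward along $GL_n/P$. By (K2), this is division by an Euler class invertible at $\xi$, followed by the trace of $\prod\Sym^{n_i}\mathbb G\to\Sym^n\mathbb G$. The latter map is \'etale at $\xi$.
\end{proof}

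\subsection{Proof of Theorem \ref{thm:punct}}

\step{1} For every $k\in\Z$, multiplication by $\sum_iz_i^k$ is an $R$-linear derivation of $A$, and it sends $e_l$ to $e_{l+k}$. Under $\phi$ it corresponds to the derivation $P_{(m,l)}\mapsto mP_{(m,l+k)}$ of $\fw$. Power sums generate $\Lambda_n$. So the length $n$ part of $\phi$ is a map of $\Lambda_n$-modules
\begin{equation}\label{eq:phi}
\bigoplus_{\lambda\vdash n}\mathcal O(Z_\lambda)\to \mathsf h(C_n),\qquad Z_\lambda=\prod_m\Sym^{r_m}\mathbb G,
\end{equation}
with $\mathsf h=K_0$. Here $r_m$ is the number of parts of $\lambda$ equal to $m$, and $Z_\lambda\to\Sym^n\mathbb G$ sends $(\xi_m)$ to $\sum m\xi_m$. These maps are finite and birational onto their images, and the images are distinct.

\step{2} By Theorem \ref{thm:rr}, $\bigoplus_nCH(C_n)$ with its Hall product is the associated graded algebra of $\bar A$. In particular it is commutative. By Lemma \ref{lem:rank}, the leading term of $\phi(P_{(m,0)})$ is the class $\theta_m$ of the closure of $C_m^\circ$. By Step 1, $\theta_m$ is killed by the ideal of the small diagonal $\mathbb G_a\subset\Sym^m\mathbb G_a$. Restriction to $C_m^\circ$ shows that $\Lambda_m\theta_m\cong\mathcal O(\mathbb G_a)$. Taking products gives the map \eqref{eq:phi} for $\mathsf h=CH$. It is the associated graded of the completion of $\phi$ at the identity.

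\step{3} We show that this map to Chow groups is injective. Otherwise, take a generic point of the support of its kernel. It is an associated point of the source, hence the generic point of the image of some $Z_\lambda$. The localized kernel is nonzero and has finite length, so it is the summand $\C(Z_\lambda)$.

By commutativity, the Hall product then kills the whole submodule generated by $\theta_{\lambda_1}\boxtimes\dots\boxtimes\theta_{\lambda_r}$ near a general point of this image. This submodule is nonzero at that point, as one sees on $\prod C^\circ_{\lambda_i}$. This contradicts Lemma \ref{lem:fact}.

\step{4} We compare Poincar\'e series, recording length $n$ and dimension $-d$ by $t^ns^d$. The source has series $\prod_{i,j\ge1}(1-t^is^j)^{-1}$.

The Chow groups of a stratum of Section \ref{sec:strata} have the series in $s$ whose value at $s=1/|\mathbb F|$ is $1/|Z(\bar y)(\mathbb F)|$, for every finite field $\mathbb F$. There are $|\mathbb F|^{m^2-m}$ nilpotent $m\times m$ matrices \cite{FH}. So the sum over all strata is
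$$\prod_{i\ge1}\ \sum_{m\ge0}\frac{t^{im}s^m}{(1-s)\cdots(1-s^m)}=\prod_{i,j\ge1}(1-t^is^j)^{-1}.$$
By the localization sequence, this bounds the series of the target from above. Hence the map of Step 3 is bijective.

\step{5} It follows that $\phi$ is an isomorphism after completion at the identity. Since $\phi$ preserves the weight, the same holds at every scalar $\xi$. At a non-scalar $\xi$, both sides factor as completed tensor products over the blocks, by Lemma \ref{lem:fact} and \eqref{eq:kunT}. So $\phi$ is an isomorphism there too. Both sides of \eqref{eq:phi} are finite $\Lambda_n$-modules, and the theorem follows. \qed

\section{The Hall Algebra of a Surface}\label{sec:surface}

\subsection{A PBW Decomposition}

For each $v\in\Z_{>0}\times\Z$, choose $p_v\in A_\fm$ whose reduction is a nonzero multiple of $\phi(P_v)$. Fix a total order on the vectors $v$. For an ordered tuple $\mathbf v=(v_1\le\dots\le v_k)$, let $\Sigma_{\mathbf v}$ be its stabilizer in the symmetric group.

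\begin{theorem}\label{thm:pbw}
The maps $\gamma\mapsto\langle p_{v_1},\dots,p_{v_k}\rangle(\gamma)$ define an isomorphism
$$\Phi:\bigoplus_{\mathbf v}K(S^k)^{\Sigma_{\mathbf v}}\to\cH(S).$$
\end{theorem}

\begin{proof}
Fix the total length $n$. The lengths of the $v_i$ define a finite map $S^k\to\Sym^nS$. For any scheme $Y$ over $\Sym^nS$, the same construction gives
$$\Phi_Y:\bigoplus_{\mathbf v}K(Y\times_{\Sym^nS}S^k)^{\Sigma_{\mathbf v}}\to K(Y\times_{\Sym^nS}Coh_n).$$
Taking invariants is exact. By (H2), the maps $\Phi_Y$ are compatible with localization sequences. By noetherian induction and continuity, it suffices to treat $Y=\operatorname{Spec}\Bbbk$ for a field $\Bbbk$. They are also compatible with pullback and transfer for finite extensions, so we may take $\Bbbk$ algebraically closed.

The point $Y$ is then a cycle $\sum m_jx_j$ with distinct $x_j$. A point of $Y\times_{\Sym^nS}S^k$ assigns each $v_i$ to some $x_j$, so that the lengths assigned to $x_j$ add up to $m_j$. So the source of $\Phi_Y$ is
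$$K(\Bbbk)\otimes\bigotimes_j\Sym(\fw)_{m_j}.$$
By \eqref{eq:kunT}, the target is $K(\Bbbk)\otimes\bigotimes_j\bar A_{m_j}$. Classes at distinct points multiply by external product, by (H3). Classes at the same point multiply as in $\bar A$, by Proposition \ref{prop:comm}. So $\Phi_Y$ is $\bigotimes_j\phi$, up to a nonzero scalar on each monomial. It is bijective by Theorem \ref{thm:punct}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\mathcal J\subset\cF$ be the span of (R1)--(R3).

\step{1} We check that $\mu(\mathcal J)=0$, leaving the other letters of a word out of the notation. For (R1) this is immediate from \eqref{eq:C}.

For (R2), the restriction $\Delta_i^*F$ is a sum of terms $\gamma f$ with $f$ symmetric in $z_i,z_{i+1}$. The first two terms of $Q$ form an antisymmetric element which restricts to $g_-$. Apply \eqref{eq:C} to them, and \eqref{eq:P} to the last term. We find that $\mu(Q_iF)$ is the sum of the classes
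$$\tfrac12\big\langle\beta_2(g_-f)+(1-q^{-1})\mu_A(z_1z_2(z_1+z_2)f)\big\rangle(\gamma),$$
which vanish by \eqref{eq:rel}.

For (R3) we have $WF=\ell_3(F\,z_1z_2z_3\cdot z_1/z_2)$, so \eqref{eq:lie} and \eqref{eq:rel} apply.

\step{2} For $v=(m,l)$ we have $[P_{(m-1,l-k)},P_{(1,k)}]=(mk-l)P_v$. So we can choose a rational multiple $f_v$ of a monomial such that $p_v=\beta_m(f_v)$ reduces to $\phi(P_v)$. Let $\mathbf v$ have lengths $m_1,\dots,m_k$, and let $\pi:S^n\to S^k$ select the first point of each block. Define
$$\Psi:\bigoplus_{\mathbf v}K(S^k)^{\Sigma_{\mathbf v}}\to\cF,\qquad
\Psi(\gamma)=(\ell_{m_1}\times\dots\times\ell_{m_k})\big(\pi^*\gamma\cdot f_{v_1}\boxtimes\dots\boxtimes f_{v_k}\big).$$
By \eqref{eq:lie} we have $\mu\Psi=\Phi$, which is bijective. It remains to prove
\begin{equation}\label{eq:span}
\cF=\operatorname{im}\Psi+\mathcal J .
\end{equation}

\step{3} We first prove a classical version of \eqref{eq:span}. Let $M$ be a covariant functor from nonempty finite sets to $\Q$-vector spaces. The example to keep in mind is $J\mapsto K(S^J)$, with pullbacks. Put
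$$\cF_n(M)=M(\{1,\dots,n\})[z_1^{\pm1},\dots,z_n^{\pm1}].$$
Let $r_i$ be the operator induced by the map which sends $i+1$ to $i$ and fixes the other elements. In the example, $\ker\Delta_i^*=\operatorname{im}(1-r_i)$. Let $\mathcal J_n(M)$ be the sum of the images of the operators
\begin{equation}\label{eq:ops}
(1-s_i)(1-r_i),\qquad (z_i-z_{i+1})^3(1+s_i),\qquad W_i\sum_{s\in\langle s_i,s_{i+1}\rangle}s .
\end{equation}
The formula for $\Psi$ makes sense for any $M$. We claim that
$$\cF_n(M)=\operatorname{im}\Psi+\mathcal J_n(M).$$

The claim passes to direct sums and quotients of functors. Every $M$ is a quotient of a sum of functors $J\mapsto\Q[\mathrm{Map}(J_0,J)]$. Such a functor is the multilinear summand of $J\mapsto E^{\otimes J}$, where $E$ is the polynomial ring on the set $J_0$. So we may assume $M(J)=E^{\otimes J}$.

In this case $\cF(M)$ is the tensor algebra of $E[z^{\pm1}]$, and $\mathcal J(M)$ is the ideal generated by \eqref{eq:L1}--\eqref{eq:L3}. By Proposition \ref{prop:lie}, the quotient is $U(\fw\otimes E)$. The claim is now the usual PBW theorem.

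\step{4} Let $I\subset K_0(S^J)$ be the ideal generated by the images of $\fm$ from all the factors. It is nilpotent, and pullbacks preserve it. Apply Step 3 to the functors
$$M(J)=I^NK(S^J)/I^{N+1}K(S^J).$$
Since $\Delta_*(1-[\omega^{-1}])=[\mathcal O_\Delta]\cdot\big((1-[\omega^{-1}])\boxtimes1\big)$, we have $Q\equiv(z_1-z_2)^3$ modulo $I$. So the images of the operators \eqref{eq:ops} lift to $\mathcal J\cap I^N\cF_n$. Therefore
$$I^N\cF_n\subset\operatorname{im}\Psi+\mathcal J+I^{N+1}\cF_n$$
for all $N\ge0$. This proves \eqref{eq:span}. \qed

\subsection{Proof of Theorem \ref{thm:local}}

Definition \ref{def:int} makes sense for any graded subalgebra $A'\subset A_\fm$ which is closed under the bracket. Note that $\int_SA_\fm=\int_SA$. So Theorem \ref{thm:local} is the case $A'=A_\fm$ of the following statement.

\begin{proposition}\label{prop:cone}
Let $D$ be a convex cone in the open right half-plane. Suppose that $A'$ contains $p_v$ for all lattice points $v\in D$, and that the monomials in these elements form a basis of $A'/\fm A'$. Then $\int_SA'\to\cH(S)$ is injective. Its image is the sum of the summands of Theorem \ref{thm:pbw} with all $v_i\in D$.
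\end{proposition}

\begin{proof}
By Theorem \ref{thm:pbw}, it is enough to show that these summands span $\int_SA'$. Filter the coefficients by the powers of $I$. Both $\Delta_i^*$ and $\Delta_{i*}$ preserve this filtration, which is finite in each length. In the associated graded, the letters may be taken modulo $\fm$.

Using \eqref{eq:P}, we reduce to words whose letters are of the form $p_v$ with $v\in D$. The hypothesis implies that $A'/\fm A'$ embeds in $\bar A$. So modulo $\fm$, the bracket $\{p_u,p_v\}$ is a multiple of $p_{u+v}$. By \eqref{eq:C}, we may therefore order the letters and average $\gamma$ over $\Sigma_{\mathbf v}$, up to such words with fewer letters. We conclude by induction on the number of letters.
\end{proof}

\section{Elliptic Hall Algebra and Shuffle Algebra}\label{sec:eha}

\subsection{The Elliptic Hall Algebra}

Let $\cE$ be the elliptic Hall algebra over $\Q(q_1,q_2)$ with trivial central charge. It has generators $u_v$ for $v\in\Z^2\setminus0$. We need the following facts. The first three are from \cite{BS}, and the last is from \cite{SV,N1}.
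\begin{enumerate}[label=(E\arabic*)]
\item The group $SL_2(\Z)$ acts on $\cE$ by $u_v\mapsto u_{gv}$.
\item For a convex cone $D$ in the open right half-plane, the monomials in the $u_v$ with $v\in D$, ordered by slope, form a basis of a subalgebra $\cE_D$.
\item Put $\alpha_j=(1-q_1^j)(1-q_2^j)(1-q^{-j})/j$. For primitive $v$, define $\vartheta_{jv}$ by $\sum_{j\ge0}\vartheta_{jv}t^j=\exp(\sum_{j\ge1}\alpha_ju_{jv}t^j)$. If the triangle with vertices $0,v',v'+v''$ has no lattice points in its interior or in the interiors of the sides $v',v''$, then $[u_{v'},u_{v''}]=\pm\vartheta_{v'+v''}/\alpha_1$.
\item The assignment $u_{(1,k)}\mapsto z^k$ embeds the subalgebra of the open right half-plane into the shuffle algebra with kernel $\zeta$.
\end{enumerate}
The sign in (E3) depends on conventions and plays no role. By (E4) and \eqref{eq:shuffle}, we may regard this subalgebra as lying in $A\otimes\Q(q_1,q_2)$, with $e_k=\hbar u_{(1,k)}$. From now on we put $p_v=\hbar u_v$.

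\begin{lemma}\label{lem:pv}
The element $p_v$ lies in $A_\fm$, and its reduction is a nonzero multiple of $\phi(P_v)$.
\end{lemma}

\begin{proof}
We use induction on the length $n$ of $v$, the case $n=1$ being clear. Among the lattice points above the line $\mathbb Rv$ whose length is strictly between $0$ and $n$, let $v'$ be one closest to the line. Then (E3) applies to $v'$ and $v''=v-v'$.

Each $\alpha_j$ is $\hbar(1-q^{-1})$ times a unit of $R_\fm$. So (E3) gives
$$\{p_{v'},p_{v''}\}=\epsilon\,p_v+(1-q^{-1})\,r.$$
Here $\epsilon$ is a unit, and $r$ is a polynomial over $R_\fm$ in elements $p_w$ of smaller length. Both assertions follow, since $\det(v',v'')\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sl2}]
Put $A_D=A_\fm\cap\cE_D$. This is a subalgebra closed under the bracket.

The module $A_\fm$ is projective over a local ring, hence free. By Lemma \ref{lem:pv} and Theorem \ref{thm:punct}, the ordered monomials in the $p_v$ are linearly independent modulo $\fm$. So any finite number of them span a direct summand of $A_\fm$. By (E2), the ordered monomials with $v\in D$ are therefore an $R_\fm$-basis of $A_D$.

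Proposition \ref{prop:cone} now gives $\cH_D=\int_SA_D$. By (E1), $g$ induces an isomorphism of $R_\fm$-algebras $A_D\to A_{gD}$. It preserves the bracket, so it induces an isomorphism $\int_SA_D\to\int_SA_{gD}$.
\end{proof}

\subsection{The Shuffle Homomorphism}

Let $S$ be projective. Zhao's homomorphism $\tau$ sends a class in $K_0(Coh_n)$ to its localization over $\Q(z_1,\dots,z_n)$, which is identified with a class on $S^n$ \cite{Z}.

\begin{corollary}\label{cor:tau}
Rationally, every element of the image of $\tau$ has the form $\tau\mu(F)$ with $F\in K_0(S^n)[z_1^{\pm1},\dots,z_n^{\pm1}]$. The map $\tau$ has a nonzero kernel in every length $n\ge2$.
\end{corollary}

\begin{proof}
The first statement is the surjectivity of $\mu$. For the second, let $x\in S$. The class $\langle p_{(n,0)}\rangle([\mathcal O_x])$ is nonzero by Theorem \ref{thm:pbw}. Since $\fm$ kills $[\mathcal O_x]$, this class depends only on the reduction of $p_{(n,0)}$. By Step 1 of the proof of Theorem \ref{thm:punct}, it is killed by the ideal of the small diagonal in $\Sym^n\Gm$. This ideal is nonzero for $n\ge2$, so the class vanishes after localization.
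\end{proof}

\end{document}
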